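\documentclass[a4paper, reqno]{amsart}

\title{Lisse principal $\mathcal{W}$-algebras and Kazhdan--Lusztig cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
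\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Zhu}{\operatorname{Zhu}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vac}{|0\rangle}

\begin{document}

\begin{abstract}
We determine all levels at which the simple affine vertex algebra of a simple Lie algebra is quasi-lisse, and all non-critical levels at which the simple principal $\W$-algebra of a simply-laced Lie algebra is lisse. We also prove that a non-critical simple principal $\W$-algebra of a simple Lie algebra or of $\osp_{1|2n}$ is lisse as soon as it has finitely many simple modules.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra or the Lie superalgebra $\osp_{1|2n}$. The principal $\W$-algebra $\W^k(\g)$ at level $k\in\C$ is the Drinfeld--Sokolov reduction of the affine vertex (super)algebra $V^k(\g)$ \cite{FF}. For a Lie algebra, its Zhu algebra is the center of $U(\g)$, by Kostant's theorem; see \cite{A07}. For $\osp_{1|2n}$, Genra \cite{G22} identifies its twisted Zhu algebra with Gorelik's ghost center. In both cases the corresponding simple modules are parametrized by central characters, whatever the level is.

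The level matters for the simple quotient $\W_k(\g)$, and the basic question is when $\W_k(\g)$ is lisse, that is, $C_2$-cofinite. Arakawa proved that it is lisse and rational at the non-degenerate admissible levels of a Lie algebra \cite{A15a,A15b}. Further lisse examples were found in \cite{CL,ACK}. Very recently, following a prediction of Xie, Adamovi\'c and Vukorepa \cite{AV} showed that $\W_{-38/7}(D_4)$ is lisse but not rational.

The parallel question for the simple affine vertex algebra $L_k(\g)$ of a Lie algebra is when it is quasi-lisse \cite{AK}, that is, when its associated variety lies in the nilpotent cone $\cN$. This holds at admissible levels \cite{A15a}, and Arakawa and Moreau found non-admissible levels at which it holds and others at which it fails \cite{AM17,AM18}. Shan, Yan and Zhao \cite{SYZ1,SYZ2} proposed a conjectural picture in terms of cells of affine Weyl groups; see also \cite{BKK}. At integer levels, it predicts that $L_k(\g)$ is quasi-lisse exactly when a certain nilpotent orbit is distinguished.

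Let $\g$ be a simple Lie algebra with dual Coxeter number $h^\vee$ and lacing number $r^\vee$. We call $k$ \emph{distinguished} if $k+h^\vee=p/q$ for coprime positive integers $p,q$ as in Table \ref{tab}.

\begin{table}[ht]
\[
\begin{array}{c|l|l}
\g & \gcd(q,r^\vee)=1 & \gcd(q,r^\vee)\neq1\\ \hline
A_n & p>n & \\
D_n & p>n,\ \text{or } p \text{ even with } p\neq n-1,\ 3p\geq 2n+2 & \\
E_6 & p=6,7\ \text{or } p\geq 9 & \\
E_7 & p=6,8\ \text{or } p\geq 10 & \\
E_8 & p=6\ \text{or } p\geq 9 & \\
B_n & p>n,\ \text{or } p \text{ odd with } 3p\geq 2n+3 & p>n,\ p\neq 2n-1\\
C_n & 2p\geq n+2,\ p\neq n & p\geq n+2\\
F_4 & p=3\ \text{or } p\geq 5 & p\geq5\\
G_2 & p\geq 2 & p\geq 4
\end{array}
\]
\caption{Distinguished levels.}\label{tab}
\end{table}

\begin{thmA}[Theorem \ref{thm:W}]
Let $\g$ be simply-laced and $k\neq-h^\vee$. Then $\W_k(\g)$ is lisse if and only if $k+h^\vee=p/q$ for coprime positive integers $p,q$ such that $\min(p,q)$ satisfies the condition on $p$ in Table \ref{tab}.
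\end{thmA}

\begin{thmB}[Theorem \ref{thm:affine}]
Let $\g$ be any simple Lie algebra and $k\in\C$. Then $L_k(\g)$ is quasi-lisse if and only if $k$ is critical or distinguished.
\end{thmB}

For $E_8$, the non-degenerate admissible levels are those with $\min(p,q)\geq30$, and Theorem A adds $22$ infinite series. For $D_4$ the condition is $\min(p,q)\geq4$, and the example of \cite{AV} is $p/q=4/7$. Theorem B proves the predicted criterion for quasi-lisseness, at all rational levels above the critical one.

For each non-simply-laced $\g$, Theorem \ref{thm:nsl} decides whether $\W_k(\g)$ is lisse at all but finitely many levels. We do not obtain a list for the remaining levels, nor for $\osp_{1|2n}$. The next theorem covers these cases too. It shows in particular that rationality implies $C_2$-cofiniteness for principal $\W$-algebras, as expected since \cite{Zhu}.

\begin{thmC}[Theorem \ref{thm:Zhu}]
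Let $\g$ be a simple Lie algebra or $\osp_{1|2n}$, and $k\neq-h^\vee$. A quotient of $\W^k(\g)$ is lisse if and only if it has finitely many simple positive-energy modules.
\end{thmC}

The proof of Theorem B rests on two observations. First, a semisimple point of the associated variety forces a parabolic Wakimoto realization to descend to $L_k(\g)$. Second, twisting functors move such a realization to infinity, and so produce infinitely many simple modules from the vacuum module. This is impossible when the relevant cell is finite. The use of twisting functors to produce $L_k(\g)$-modules comes from \cite{A16}, and the role of the cell was foreseen in \cite{SYZ1,SYZ2}. The implication we prove resembles the theorem of \cite{AGKRRV} that Hecke eigensheaves have nilpotent singular support. Theorem A is deduced by means of the coset construction \cite{ACL,ACK}.

Sect.~\ref{sec:var} contains a density lemma, which we apply to Wakimoto realizations in Sect.~\ref{sec:Wak}. In Sect.~\ref{sec:twist} and Sect.~\ref{sec:cells} we show that quasi-lisseness is equivalent to the finiteness of a cell. We derive Table \ref{tab} and Theorem B in Sect.~\ref{sec:levels}. Theorems A and C are proved in Sect.~\ref{sec:W} and Sect.~\ref{sec:Zhu}.

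\section{Associated varieties}\label{sec:var}

For a vertex superalgebra $V$, let $C_2(V)$ be the span of all $a_{(-2)}b$ and set $R_V=V/C_2(V)$. This is a supercommutative algebra, and $V$ is called lisse if $\dim R_V<\infty$. The associated variety $X_V$ is the set of algebra homomorphisms $R_V\to\C$. For an ideal $I\subset V$, the variety $X_{V/I}$ is the zero locus of $I$ in $X_V$. If $V$ is $\Z_{\geq0}$-graded, $R_V$ surjects onto the associated graded algebra of the Zhu algebra $\Zhu V$.

\begin{lemma}\label{lem:dense}
Let $F=\bigoplus_{d\in\frac12\Z_{\geq0}}F_d$ be a vertex superalgebra graded by conformal weights. Let $\varphi\colon V\to F$ be a homomorphism, not necessarily graded, such that
\begin{align}\label{eq:onto}
R_V\to R_F/(R_F)_{>d}\ \text{ is surjective for all } d.
\end{align}
Let $x\in X_F$ vanish on $(R_F)_{>0}$. If $I\subset V$ is an ideal and $x\circ\varphi\in X_{V/I}$, then $\varphi(I)$ generates a proper ideal of $F$.
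\begin{proof}
We first show by induction on $d$ that $F=\varphi(V)+F_{>d}$. We may assume that $F=\varphi(V)+F_{\geq d}$, which is trivial for $d=0$. Given $a,b\in F$, choose $a',b'\in V$ with $a-\varphi(a')$ and $b-\varphi(b')$ in $F_{\geq d}$. Since all weights are non-negative,
\[
a_{(-2)}b-\varphi(a'_{(-2)}b')\in F_{\geq d+1}.
\]
Thus $C_2(F)\subset\varphi(V)+F_{>d}$, and \eqref{eq:onto} completes the induction.

Set $\overline I=\bigcap_d(\varphi(I)+F_{>d})$. It is stable under the translation operator. Let $a\in F$, $b\in\overline I$ and $n\in\Z$. For every $d$ we can approximate $a$ and $b$ modulo $F_{>d}$ by elements of $\varphi(V)$ and $\varphi(I)$, so $a_{(n)}b\in\varphi(I)+F_{>d-n-1}$. Hence $\overline I$ is an ideal containing $\varphi(I)$. It is proper because $x$ vanishes on $\varphi(I)+F_{>0}$.
\end{proof}
\end{lemma}

In our applications $F$ has a tensor factor $\pi_\fz$, the Heisenberg vertex algebra of a space $\fz$ with a non-degenerate form. For $\chi\in\fz^*$, let $\tau_\chi$ be the automorphism of $F$ that sends $b\in\fz$ to $b+\chi(b)\vac$ and fixes the other tensor factors. We write $\pi_{\fz,\nu}$ for the Fock module of highest weight $\nu\in\fz^*$.

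\section{Wakimoto realizations}\label{sec:Wak}

Until Sect.~\ref{sec:Zhu}, $\g$ is a simple Lie algebra of rank $r$, with adjoint group $G$, Cartan subalgebra $\h$, root system $\Delta$ and Weyl group $W$. We identify $\g$ with $\g^*$ by the invariant form for which long roots have square length $2$. Set $\kappa=k+h^\vee$ and assume $\kappa\neq0$. Let $\widehat\g$ be the affine Kac--Moody algebra, with positive roots $\widehat\Delta_+$, Verma modules $M(\lambda)$ and simple quotients $L(\lambda)$. For a quotient $V$ of $V^k(\g)$, the variety $X_V$ is a closed $G$-stable cone in $\g$.

Let $\fp=\fl\oplus\fu$ be a standard parabolic subalgebra and $\fp^-$ its opposite. Set $U=\exp\fu$ and $\fl'=[\fl,\fl]$, and let $\fz$ be the center of $\fl$. The Wakimoto realization \cite[Theorem 6.3.1]{Fr} is a graded homomorphism
\[
\Upsilon_\fp\colon V^k(\g)\to F=\cA_U\otimes\pi_\fz\otimes V(\fl').
\]
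Here $\cA_U$ is the $\beta\gamma$-system of $U$, with $\gamma$ of weight $0$. The form on $\fz$ is $\kappa(\cdot|\cdot)$, and $V(\fl')$ is a universal affine vertex algebra of $\fl'$ at a non-critical level. We use the following standard properties.
\begin{enumerate}
\item[(W1)] The currents of $\fu$ are mapped into $\cA_U$, which is free over the enveloping algebra of $t^{-1}\fu[t^{-1}]$. Its character is $\prod(1-e^{-\beta})^{-1}$, over the positive real roots $\beta$ whose finite part is not a root of $\fl$.
\item[(W2)] We have $R_F=\C[U\times\fp^-]$, graded by the degree along $\fp^-$. The induced map $X_F\to\g$ is the moment map $(g,y)\mapsto\Ad(g)y$.
\item[(W3)] The vector $\vac\otimes e^\nu\otimes\vac$ of $\cA_U\otimes\pi_{\fz,\nu}\otimes V(\fl')$ is a highest weight vector for $\widehat\g$ of weight $\nu+k\Lambda_0$.
\end{enumerate}

\begin{proposition}\label{prop:descent}
Let $V$ be a quotient of $V^k(\g)$ with $X_V\not\subset\cN$. Then there are $\fp\neq\g$ and a non-zero quotient $B$ of $V(\fl')$ such that $\Upsilon_\fp$ induces a homomorphism
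\[
V\to\cA_U\otimes\pi_\fz\otimes B.
\]
In particular, $L(\nu+k\Lambda_0)$ is a $V$-module for every $\nu\in\fz^*$.
\begin{proof}
Write $V=V^k(\g)/I$. The closure of an adjoint orbit contains the semisimple parts of its elements. So $X_V$ contains a non-zero $\chi\in\h$ whose centralizer is a standard Levi subalgebra $\fl$. Take the corresponding $\fp$ and set $\varphi=\tau_\chi\circ\Upsilon_\fp$. By (W2), $\varphi$ induces the map
\[
U\times\fp^-\to\g,\qquad (g,y)\mapsto\Ad(g)(\chi+y).
\]
Since $\ad\chi$ is invertible on $\fu$, this map is \'etale along $U\times\{0\}$, and it maps $U\times\{0\}$ isomorphically onto the closed subvariety $\chi+\fu$. It is therefore a closed embedding on every infinitesimal neighborhood of $U\times\{0\}$, which is \eqref{eq:onto}.

Lemma \ref{lem:dense} with $x=(1,0)$ shows that $\varphi(I)$ generates a proper ideal of $F$. Since $\tau_\chi$ is an automorphism, so does $\Upsilon_\fp(I)$. As $\cA_U\otimes\pi_\fz$ is simple, this ideal is $\cA_U\otimes\pi_\fz\otimes I'$ for a proper ideal $I'$ of $V(\fl')$. Set $B=V(\fl')/I'$. The last assertion follows from (W3).
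\end{proof}
\end{proposition}

\section{Twisting functors}\label{sec:twist}

In this section and the next, $\kappa=p/q$ with coprime positive integers $p,q$. Let $\hW=\langle s_0,\dots,s_r\rangle$ be the Weyl group of $\widehat\g$, with the dot action $w\cdot\lambda=w(\lambda+\widehat\rho)-\widehat\rho$. Translations act by
\[
t_\gamma(\lambda)=\lambda+\lambda(K)\gamma-\bigl((\lambda|\gamma)+\tfrac12|\gamma|^2\lambda(K)\bigr)\delta .
\]
Let $\hW_k\subset\hW$ be the integral Weyl group of $k\Lambda_0$. It has finite index. The set $\cU$ of elements of $\hW$ that keep all positive integral roots positive is a set of representatives of $\hW/\hW_k$. Since $\kappa>0$, the orbit $\hW_k\cdot k\Lambda_0$ has a largest element $\lambda_+$.

Set $\Omega=\hW\cdot k\Lambda_0$. Every element of $\Omega$ lies below one of the finitely many weights $u\cdot\lambda_+$ with $u\in\cU$. An element $\mu\in\Omega$ is determined by $\bar\mu=\mu|_\h$, because $|\mu+\widehat\rho|^2$ is constant on $\Omega$. If $M\in\cO$ and $\ch M=\sum_{\mu\in\Omega}c_\mu\ch M(\mu)$, we write $[M]$ for the function $\mu\mapsto c_\mu$. Every function on $\Omega$ is uniquely a possibly infinite linear combination of the $[L(\mu)]$. The group $\hW$ acts on these functions through the dot action.

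Let $f_i\in\widehat\g_{-\alpha_i}$ be a Chevalley generator. For a weight module $M$ on which $f_i$ is injective, Arkhipov's twisting functor \cite{Ark} is given by
\[
T_iM=(M[f_i^{-1}]/M)^{s_i},
\]
where the superscript denotes the twist by the standard lift of $s_i$ to $\operatorname{Aut}\widehat\g$.

\begin{lemma}\label{lem:twist}
Let $L=L(\mu)$ with $\mu\in\Omega$.
\begin{enumerate}
\item If $f_i$ is injective on $L$, then $T_iL\in\cO$ and $[T_iL]=s_i[L]$. Otherwise $s_i[L]=-[L]$.
\item If $L$ is an $L_k(\g)$-module, so are $T_iL$ (when defined) and the twists of $L$ by the diagram automorphisms in the extended affine Weyl group.
\end{enumerate}
\begin{proof}
(1) Write the Weyl--Kac denominator as $(1-e^{-\alpha_i})R'$, so that $R'$ is $s_i$-invariant. If $f_i$ is injective and $P=\ch(L/f_iL)$, then
\[
\ch L=\frac{P}{1-e^{-\alpha_i}},\qquad \ch T_iL=\frac{e^{-\alpha_i}s_i(P)}{1-e^{-\alpha_i}}.
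\]
If $[L]=(c_\nu)$, then $P=\sum c_\nu e^\nu/R'$. Hence $\ch T_iL=\sum c_\nu\ch M(s_i\cdot\nu)$, and $T_iL\in\cO$ because $\Omega$ is bounded above by finitely many weights. If $f_i$ is not injective, it is locally nilpotent, and $\ch L$ is $s_i$-invariant.

(2) Compare \cite{A16}. Let $\mathcal I$ be the span of the modes of the elements of the maximal ideal of $V^k(\g)$. It is stable under $\ad\widehat\g$, and real root vectors act on it locally nilpotently. So $\mathcal I$ is stable under $s_i$. The module $L[f_i^{-1}]$ is smooth, and for $a\in\mathcal I$ and $v\in L$ we have
\[
af_i^{-m}v=\sum_{j\geq0}\binom{m+j-1}{j}f_i^{-m-j}(\ad f_i)^j(a)\,v=0 .
\]
Thus $T_iL$ is an $L_k(\g)$-module. The diagram automorphisms in question are composites of elements of $G$ and spectral flows, which preserve $L_k(\g)$-modules \cite{Li}.
\end{proof}
\end{lemma}

\begin{definition}
Let $\cS$ be the smallest subset of $\Omega$ containing $k\Lambda_0$ such that, for all $\mu\in\cS$ and all $i$, the expansion of $s_i[L(\mu)]$ involves only $[L(\nu)]$ with $\nu\in\cS$.
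\end{definition}

By Lemma \ref{lem:twist}, $L(\mu)$ is an $L_k(\g)$-module for every $\mu\in\cS$.

For $w\in\hW$, set $\Inv(w)=\{\beta\in\widehat\Delta_+\mid w\beta<0\}$ and $\fn_w=\bigoplus_{\beta\in\Inv(w)}\widehat\g_{-\beta}$. We say that a weight module $M$ has \emph{type} $(w,\lambda)$ if $M=U(\fn_w)\otimes E$ for a subspace $E$ spanned by weight vectors such that, coefficientwise,
\[
\ch E\leq e^\lambda\prod_{\beta\in\widehat\Delta_+\setminus\Inv(w)}(1-e^{-\beta})^{-\operatorname{mult}\beta}.
\]
In that case $\ch M\leq\ch M(\lambda)$.

\begin{lemma}\label{lem:push}
Suppose that $\cS$ is finite. If a module $M$ of type $(w,\lambda)$ has a submodule $L(\mu)$ with $\mu\in\cS$, then $\nu\leq w\cdot\lambda$ for some $\nu\in\cS$.
\begin{proof}
We use induction on the length of $w$, the case $w=1$ being clear. Choose $i$ such that $w'=ws_i<w$. Then $\fn_w=\C f_i\ltimes s_i(\fn_{w'})$. Hence $f_i$ is injective on $M$, and
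\[
M[f_i^{-1}]/M=U(s_i(\fn_{w'}))\otimes f_i^{-1}\C[f_i^{-1}]\otimes E .
\]
Since $\widehat\Delta_+\setminus\Inv(w')=\{\alpha_i\}\sqcup s_i(\widehat\Delta_+\setminus\Inv(w))$, the module $T_iM$ has type $(w',s_i\cdot\lambda)$.

The natural map $T_iL(\mu)\to T_iM$ is not zero. Indeed, otherwise $L(\mu)[f_i^{-1}]\subset M$, and $\mu+m\alpha_i$ would be a weight of $M$ for all $m\geq0$. By Lemma \ref{lem:twist}, all simple subquotients of the image have highest weights in $\cS$. As $\cS$ is finite, the image has finite length, so it contains some $L(\mu')$ with $\mu'\in\cS$. Now apply the induction hypothesis to $T_iM$.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm:S}
The following are equivalent.
\begin{enumerate}
\item $L_k(\g)$ is quasi-lisse.
\item $L_k(\g)$ has finitely many simple highest weight modules.
\item $\cS$ is finite.
\end{enumerate}
\begin{proof}
If (1) holds, then $R_{L_k(\g)}^G$ is finite-dimensional. So is the image of the center of $U(\g)$ in $\Zhu L_k(\g)$, which gives (2). Since $\cS$ labels distinct $L_k(\g)$-modules, (2) implies (3).

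Suppose that (3) holds and (1) fails. By Proposition \ref{prop:descent}, $L(k\Lambda_0)$ embeds in some $M=\cA_U\otimes\pi_\fz\otimes B$ with $\fu\neq0$. Let $\gamma\in\fz$ be an element of the coroot lattice that is positive on the roots of $\fu$. Then
\[
\Inv(t_{-\gamma})=\{-\alpha+m\delta\mid \g_\alpha\subset\fu,\ 1\leq m\leq(\alpha|\gamma)\},
\]
so $\fn_{t_{-\gamma}}\subset t^{-1}\fu[t^{-1}]$. By (W1), $M$ has type $(t_{-\gamma},k\Lambda_0)$. Lemma \ref{lem:push} gives $\nu\in\cS$ with $\nu\leq t_{-\gamma}\cdot k\Lambda_0$. The coefficient of $\delta$ in $\nu$ is thus at most $(\rho|\gamma)-\kappa|\gamma|^2/2$. This tends to $-\infty$ along the multiples of $\gamma$, contradicting (3).
\end{proof}
\end{theorem}

\section{Cells}\label{sec:cells}

A real root $\alpha+m\delta$ is integral for $k\Lambda_0$ if and only if $2m\kappa/(\alpha|\alpha)\in\Z$. Let $\g^\sharp$ be the Langlands dual of $\g$ if $\gcd(q,r^\vee)=1$, and let $\g^\sharp=\g$ otherwise. Denote its root lattice by $Q^\sharp$. Then $\hW_k$ acts on the weights $\bar\mu+\rho$ as the affine Weyl group $W\ltimes pQ^\sharp$, and its simple reflections include $s_1,\dots,s_r$. The stabilizer of $\lambda_+$ is a finite standard parabolic subgroup $W_J$ of $\hW_k$. Let $w_J$ be its longest element.

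All Coxeter-theoretic notions below refer to $\hW_k$. Let $C_y=\sum_zP_{z,y}(1)z$ be the Kazhdan--Lusztig basis of $\Z[\hW_k]$. Let $D_y\colon\hW_k\to\Z$ be the dual basis, so that every function on $\hW_k$ is a possibly infinite combination of the $D_y$. The preorder $x\leq_Ly$ is generated by the relation that $D_y$ occurs in a left translate of $D_x$, and similarly for $\leq_R$. Write $\mathcal L(x)$ and $\mathcal R(x)$ for the descent sets. We need the following known results.
\begin{enumerate}
\item[(C1)] \cite[Theorem 1.1]{KT} If $J\subset\mathcal R(x)$, the push-forward of $D_x$ along $y\mapsto y\cdot\lambda_+$ is $[L(x\cdot\lambda_+)]$. The same formula holds for the weights $u\cdot\lambda_+$ with $u\in\cU$, so that $u[L(x\cdot\lambda_+)]=[L(ux\cdot\lambda_+)]$.
\item[(C2)] \cite{L03} If $x\leq_Ly$ then $\mathcal R(x)\supset\mathcal R(y)$, and if $x\leq_Ry$ then $\mathcal L(x)\supset\mathcal L(y)$. If $x\leq_Ly$ and $x\sim_{LR}y$, then $x\sim_Ly$. A left cell and a right cell in the same two-sided cell intersect.
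\item[(C3)] \cite{LX} Every two-sided cell contains an element $z$ with $s_1,\dots,s_r\notin\mathcal L(z)$.
\item[(C4)] \cite[Theorems 4.8, 8.1 and \S6]{L89} Two-sided cells correspond bijectively to nilpotent orbits of $\g^\sharp$, and the finite cells correspond to the distinguished orbits. The orbit of the cell of $w_J$ has Springer representation $j_{W_J}^W(\sgn)$, and its codimension in the nilpotent cone is twice the length of $w_J$.
\end{enumerate}
In (C4), $j$ is truncated induction, and $W_J$ is embedded in $W$ by taking linear parts. If $s\in J\setminus\mathcal R(x)$, then $D_x(ys)=-D_x(y)$, so the push-forward of $D_x$ is zero.

Let $\Gamma$ be the left cell of $w_J$. Let $x_0$ be the element with $J\subset\mathcal R(x_0)$ and $x_0\cdot\lambda_+=k\Lambda_0$. Recall that $J\subset\mathcal R(x)$ is equivalent to $x\leq_Lw_J$.

\begin{lemma}\label{lem:vac}
$x_0\in\Gamma$.
\begin{proof}
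By (C2) and (C3), there is $z\in\Gamma$ with $s_1,\dots,s_r\notin\mathcal L(z)$. Set $\mu=z\cdot\lambda_+$ and $\xi=\bar\lambda_++\rho$. Using $\nu\mapsto\bar\nu+\rho$, regard $N=[L(\mu)]$ as a function on $\h^*$ supported on $\hW_k\xi$. It is anti-invariant under $W$. By Lemma \ref{lem:twist}(1), $\bar\mu$ is therefore the highest weight of a finite-dimensional simple $\g$-module $E$. Define a function on $\hW_k\xi$ by
\[
N'(\zeta)=\sum_\eta\dim E_\eta\; N(\zeta+\eta).
\]
For a dominant integral weight $\lambda$, the sum $\sum_{w\in W}\sgn(w)\dim E_{w(\lambda+\rho)-\rho}$ is the multiplicity in $E$ of the simple module of highest weight $\lambda$. Hence
\[
N'(\rho)=N(\bar\mu+\rho)=1 .
\]

Since the character of $E$ is $W$-invariant, $N'(y\xi)=\sum_\eta\dim E_\eta\,N(y(\xi+\eta))$ for $y\in\hW_k$. Only the $\eta$ with $\xi+\eta\in\hW_k\xi$ contribute, and $N(y\xi)=\sum_{v\in W_J}D_z(yv)$. So $y\mapsto N'(y\xi)$ is a finite sum of right translates of $D_z$. By (C1), $N'$ is a combination of the $[L(y\cdot\lambda_+)]$ with $z\leq_Ry$ and $J\subset\mathcal R(y)$.

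For such $y$ we have $\mathcal L(y)\subset\mathcal L(z)$, so $\nu=y\cdot\lambda_+$ has dominant integral finite part. Moreover $[L(\nu)]$ is supported on points of norm at least $|\bar\nu+\rho|$, as $\kappa>0$. It thus vanishes at $\rho$ unless $\bar\nu=0$. Since $N'(\rho)\neq0$, we obtain $z\leq_Rx_0$. Together with $x_0\leq_Lw_J\sim_Lz$ and (C2), this gives $x_0\sim_Lw_J$.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm:cell}
We have $\cS=\{ux\cdot\lambda_+\mid u\in\cU,\ x\in\Gamma\}$. The vertex algebra $L_k(\g)$ is quasi-lisse if and only if the orbit $\mathbb O_k\subset\g^\sharp$ of the two-sided cell of $w_J$ is distinguished.
\begin{proof}
By Lemma \ref{lem:vac}, $\Gamma=\{y\mid x_0\leq_Ly,\ J\subset\mathcal R(y)\}$. By (C1), the space of combinations of the $[L(x\cdot\lambda_+)]$ with $x\in\Gamma$ is stable under $\hW_k$. Since $\hW=\cU\hW_k$, the set $\cS$ is contained in the stated set. Conversely, any $x\in\Gamma$ is reached from $x_0$ by a chain of generating relations for $\leq_L$ inside $\Gamma$. Hence $x\cdot\lambda_+\in\cS$, and then $ux\cdot\lambda_+\in\cS$ by (C1).

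By Theorem \ref{thm:S}, $L_k(\g)$ is quasi-lisse if and only if $\Gamma$ is finite. In Lusztig's asymptotic ring \cite[Chapter 18]{L03}, every basis element of the two-sided cell of $\Gamma$ occurs in a product $t_xt_{y^{-1}}$ with $x,y\in\Gamma$. So $\Gamma$ is finite if and only if its two-sided cell is finite, and (C4) applies.
\end{proof}
\end{theorem}

\section{Distinguished levels}\label{sec:levels}

For $\kappa=p/q>0$, the stabilizer of $k\Lambda_0$ is generated by the reflections in the roots $\alpha+m\delta$ with $(\rho|\alpha)+m\kappa=0$. Their finite parts form the root system
\[
\Phi_k=\begin{cases}\{\alpha\in\Delta\mid(\rho|\alpha)\in p\Z\}&\text{if }\gcd(q,r^\vee)=1,\\ \{\alpha\in\Delta\mid(\rho|\alpha^\vee)\in p\Z\}&\text{otherwise.}\end{cases}
\]
Thus $\mathbb O_k$ has Springer representation $j_{W(\Phi_k)}^W(\sgn)$ and codimension $|\Phi_k|$ in the nilpotent cone. We refer to \cite[Chapter 13]{Carter} for nilpotent orbits and the Springer correspondence. Closely related lists of orbits appear in \cite{A15a,SYZ2}.

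\begin{proposition}\label{prop:table}
The orbit $\mathbb O_k$ is distinguished if and only if $k$ is distinguished.
\begin{proof}
In type $A_n$ only the regular orbit is distinguished, and $\Phi_k=\emptyset$ if and only if $p>n$.

\emph{Types $B$, $C$, $D$.} Sort the numbers $\pm\rho_i$, where $\rho_i$ are the standard coordinates of $\rho$, by their residues modulo $p$. For $C_n$ with $q$ odd, use residues modulo $2p$ instead. A pair of distinct opposite residues of multiplicity $m$ contributes a factor $A_{m-1}$ to $\Phi_k$. The residues equal to their own negatives contribute a subsystem of a smaller root system of the same type as $\Delta$. Either it is that whole root system, and the sign representation gives the zero orbit, or it is one of the following, with $m\geq m'\geq1$:
\begin{align*}
D_m\times D_{m'}\subset D_{m+m'}&:\quad (3,2^{2m'-2},1^{2m-2m'+1}),\\
D_m\subset B_m\ (q\text{ odd})&:\quad (2,1^{2m-2}),\\
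C_m\times C_{m'}\subset C_{m+m'}\ (q\text{ odd})&:\quad (2^{2m'},1^{2m-2m'+1}).
\end{align*}
The partition shown is that of the orbit attached to $j(\sgn)$. Truncated induction from a parabolic subgroup corresponds to induction of orbits \cite{LS}. So each factor $A_{m-1}$ adds two columns of length $m$ to the Young diagram.

Define $a$ and the remainder $b$ by the Euclidean division indicated below. If $a=0$, then $\mathbb O_k$ is regular. Otherwise we obtain the following partitions, none of which needs a collapse.
{\small
\[
\begin{array}{l|l|l|l}
 & & a\text{ odd} & a\text{ even}\\ \hline
D_n,\ p\text{ odd} & 2n-1=ap+b & (p^a,b+1) & (p^a,b,1)\\
D_n,\ p\text{ even} & 2n-1=ap+b & (p+1,p^{a-1},b) & (p+1,p^{a-2},p-1,b,1)\\
B_n,\ p\text{ even} & 2n=ap+b & (p^a,b) & (p^a,b)\\
B_n,\ pq\text{ odd} & 2n=ap+b & (p+1,p^{a-1},b-1) & (p+1,p^{a-2},p-1,b)\\
B_n,\ q\text{ even} & 2n=ap+b & (p^a,b,1) & (p^a,b+1)\\
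C_n,\ q\text{ odd} & 2n+1=a(2p)+b & ((2p)^{a-1},2p-1,b,1) & ((2p)^a,b)\\
C_n,\ q\text{ even} & 2n+1=ap+b & (p^{a-1},p-1,b) & (p^a,b-1)
\end{array}
\]}%
An orbit is distinguished if and only if its non-zero parts are distinct. This gives Table \ref{tab} in these types.

\emph{Exceptional types.} Set $c=|\Phi_k|/2$. In type $E$, and whenever $\gcd(q,r^\vee)\neq1$, we have $c=\sum_i\lfloor m_i/p\rfloor$, where the $m_i$ are the exponents. In the other two cases, $c$ counts the multiples of $p$ among the integer values of $(\rho|\alpha)$ for $\alpha>0$. These values are
\[
G_2:\ 1,2,3;\qquad F_4:\ 1,1,1,2,2,2,3,3,3,4,4,5,5,6,7,8.
\]
The half-codimensions of the distinguished orbits are
\begin{gather*}
G_2:\ 0,1;\qquad F_4:\ 0,1,2,4;\qquad E_6:\ 0,1,3;\\
E_7:\ 0,1,2,3,5,7;\qquad E_8:\ 0,1,\dots,8,10,16 .
\end{gather*}
The values of $p$ in Table \ref{tab} are exactly those for which $c$ is in this list. For these $p$ there is only one orbit of codimension $2c$, except in the following cases.
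\[
\begin{array}{c|c|c|c}
\g&p&\Phi_k&\mathbb O_k\\ \hline
E_7&10,11&(3A_1)'&E_7(a_3)\\
E_7&6&2A_2+A_1&E_7(a_5)\\
E_8&15,16,17&4A_1&E_8(a_4)\\
E_8&12,13&A_2+3A_1&E_8(a_5)\\
E_8&10,11&2A_2+2A_1&E_8(a_6)\\
E_8&9&A_3+A_2+A_1&E_8(b_6)\\
E_8&6&A_4+A_3&E_8(a_7)
\end{array}
\]
In each row, the root tables show that the roots of height $p$ form a base of $\Phi_k$ of the stated type. They form an antichain in the root poset, so they are conjugate to a set of simple roots \cite{So}. In the first row their sum is not twice a weight, which excludes $(3A_1)''$. Hence $\mathbb O_k$ is the Richardson orbit for a Levi subalgebra of the stated type. This Levi subalgebra is the Jacobson--Morozov Levi subalgebra of the distinguished orbit in the last column, which identifies $\mathbb O_k$.
\end{proof}
\end{proposition}

\begin{theorem}\label{thm:affine}
$L_k(\g)$ is quasi-lisse if and only if $k$ is critical or distinguished.
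\begin{proof}
At the critical level the associated variety of the simple graded quotient is $\cN$ \cite{FF,FG}. If $\kappa\notin\Q_{\geq0}$, then $V^k(\g)$ is simple \cite{GK}, and the associated variety is $\g$. For $\kappa\in\Q_{>0}$, combine Theorem \ref{thm:cell} and Proposition \ref{prop:table}.
\end{proof}
\end{theorem}

\section{Principal $\W$-algebras}\label{sec:W}

Let $H$ be the principal Drinfeld--Sokolov reduction and $\Sigma\subset\g$ the Kostant slice, which meets $\cN$ in one point. By \cite{A15a}, $H(L_k(\g))$ is a quotient of $\W^k(\g)$, possibly zero, and
\begin{align}\label{eq:DS}
X_{H(L_k(\g))}=X_{L_k(\g)}\cap\Sigma .
\end{align}

\begin{lemma}\label{lem:nonzero}
If $\g$ is simply-laced and $\kappa=p/q$ with $0<p<q$, then $\cN\subset X_{L_k(\g)}$.
\begin{proof}
The integral roots are the $\alpha+m\delta$ with $q\mid m$. So $\xi=\bar\lambda_++\rho$ is a dominant integral weight with $(\xi|\alpha)\leq p<q$ for all $\alpha\in\Delta$. The element $u=t_{-\xi}$ of the extended affine Weyl group sends $\alpha+m\delta$ to $\alpha+(m+(\alpha|\xi))\delta$, and thus keeps the positive integral roots positive. It is therefore the product of a diagram automorphism and an element of $\cU$. By Theorem \ref{thm:cell} and Lemma \ref{lem:twist}(2), $L(u\cdot\lambda_+)$ is an $L_k(\g)$-module.

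Its top space is the simple $\g$-module of highest weight $(1-\kappa)\xi-\rho$. The number $(1-\kappa)(\xi|\alpha)$ is an integer only if it is zero, so this top space is a Verma module. Its annihilator has associated variety $\cN$. Since $R_{L_k(\g)}$ surjects onto $\operatorname{gr}\Zhu L_k(\g)$, the lemma follows.
\end{proof}
\end{lemma}

Let $\g$ be simply-laced, $\kappa'=k'+h^\vee>0$ and $\kappa=\kappa'/(\kappa'+1)$. By \cite[Main Theorem 2]{ACL}, there is an isomorphism of conformal vertex algebras
\begin{align}\label{eq:ACL}
\W^k(\g)\simeq(V^{k'}(\g)\otimes L_1(\g))^{\g[t]} .
\end{align}
The next lemma is known, see \cite{ACK}. We include its short proof.

\begin{lemma}\label{lem:coset}
In this situation, $\W_k(\g)\simeq(L_{k'}(\g)\otimes L_1(\g))^{\g[t]}$.
\begin{proof}
Let $M$ be $V^{k'}(\g)\otimes L_1(\g)$ or $L_{k'}(\g)\otimes L_1(\g)$, and let $S_0$ be the Sugawara operator $L_0$ of the diagonal action. It preserves the finite-dimensional graded pieces of $M$. On vectors killed by $t\g[t]$, it acts as the Casimir element of $\g$ divided by $2(\kappa'+1)$. Positive modes lower its generalized eigenvalues. Hence all its eigenvalues are non-negative, and its generalized kernel is $M^{\g[t]}$.

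By \eqref{eq:ACL}, the commutant in the lemma is therefore a quotient of $\W^k(\g)$. Since $S_0$ is self-adjoint, the invariant bilinear form of $L_{k'}(\g)\otimes L_1(\g)$ remains non-degenerate on this commutant, so the commutant is simple.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:other}
$\W_k(\g)$ is not lisse if $\kappa\notin\Q_{\geq0}$, or if $\g$ is simply-laced and $\kappa=1$.
\begin{proof}
Let $\kappa\notin\Q_{\geq0}$. Then every $\ch L(\lambda)$ of level $k$ is a finite combination of Verma characters. By the character formula of \cite{A07}, the normalized character of $\W_k(\g)$ is
\[
Z(\tau)=\eta(\tau)^{-r}\sum_jc_je^{2\pi ia_j\tau},
\]
with a finite sum. So $\eta(\tau)^rZ(-1/\tau)$ is asymptotic to a non-zero multiple of a negative power of $\tau$ as $\tau\to i\infty$. If $\W_k(\g)$ were lisse, $Z$ would satisfy a modular linear differential equation \cite{Zhu,AK}. Then $\eta(\tau)^rZ(-1/\tau)$ would be a finite sum of terms $\tau^je^{2\pi is\tau}g(e^{2\pi i\tau})$, with $j\in\Z_{\geq0}$ and $g$ holomorphic at $0$. Such a sum decays exponentially if it tends to zero, a contradiction.

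Let $\g$ be simply-laced and $\kappa=1$. Identify the Heisenberg vertex algebra with the subspace of $\h$-weight zero in the lattice vertex algebra $L_1(\g)$. The screening operators become the Chevalley generators of a maximal nilpotent subalgebra of $\g$, so the Miura map embeds $\W^k(\g)$ in $L_1(\g)^\g$. By the Weyl denominator formula, the latter has graded dimension $\prod_{\alpha>0}(1-x^{(\rho|\alpha)})\prod_{m\geq1}(1-x^m)^{-r}$, as does $\W^k(\g)$. Hence they coincide. The invariant form of $L_1(\g)$ is non-degenerate on $L_1(\g)^\g$, so $\W^k(\g)$ is simple, and it is not lisse.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm:W}
Let $\g$ be simply-laced and $\kappa\neq0$. Then $\W_k(\g)$ is lisse if and only if $\kappa=p/q$ for coprime positive integers $p,q$ such that $\min(p,q)$ satisfies the condition on $p$ in Table \ref{tab}.
\begin{proof}
Feigin--Frenkel duality $\kappa\leftrightarrow1/\kappa$ holds at all non-critical levels \cite{FF,AFO}. By this and Lemma \ref{lem:other}, we may assume that $\kappa=p/q$ with $0<p<q$.

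If $p$ is in the table, then $X_{L_k(\g)}=\cN$ by Theorem \ref{thm:affine} and Lemma \ref{lem:nonzero}. By \eqref{eq:DS}, $H(L_k(\g))$ is non-zero and lisse. So its quotient $\W_k(\g)$ is lisse.

If $p$ is not in the table, set $\kappa'=p/(q-p)$, so that $\kappa=\kappa'/(\kappa'+1)$. By Theorem \ref{thm:affine}, $L_{k'}(\g)$ is not quasi-lisse. Proposition \ref{prop:descent} gives $\fz\neq0$ such that $L(\nu+k'\Lambda_0)$ is an $L_{k'}(\g)$-module for all $\nu\in\fz^*$. By Lemma \ref{lem:coset}, $\W_k(\g)$ acts on $L(\nu+k'\Lambda_0)\otimes L_1(\g)$. The product of the highest weight vectors lies in the top space, and its conformal weight for $\W_k(\g)$ is
\[
\frac{(\nu|\nu+2\rho)}{2\kappa'}-\frac{(\nu|\nu+2\rho)}{2(\kappa'+1)} .
\]
This takes infinitely many values. Hence $\Zhu\W_k(\g)$ is infinite-dimensional, and $\W_k(\g)$ is not lisse.
\end{proof}
\end{theorem}

\begin{theorem}\label{thm:nsl}
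Let $\g$ be any simple Lie algebra and $\kappa\in\Q_{>0}$. Suppose that $2m\kappa/(\alpha|\alpha)\notin\Z$ for all $\alpha>0$ and $1\leq m\leq\operatorname{ht}\alpha$. Then $\W_k(\g)$ is lisse if and only if $k$ is distinguished.
\begin{proof}
Under this hypothesis, \cite[Theorem 9.1.4]{A07} shows that for dominant integral $\nu$, the module $H(L(\nu+k\Lambda_0))$ is simple, with central character given by $W(\nu+\rho-\kappa\rho^\vee)$. In particular $H(L_k(\g))=\W_k(\g)$. If $k$ is distinguished, this is lisse by \eqref{eq:DS} and Theorem \ref{thm:affine}. Otherwise, the space $\fz^*$ of Proposition \ref{prop:descent} contains infinitely many dominant integral weights, and these give infinitely many simple $\W_k(\g)$-modules.
\end{proof}
\end{theorem}

The hypothesis holds when $q\geq r^\vee h$, where $h$ is the Coxeter number. When $p\geq r^\vee h$, it holds for the Feigin--Frenkel dual. So only finitely many levels are left undecided for each non-simply-laced $\g$.

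\section{Zhu algebras of quotients of $\W^k(\g)$}\label{sec:Zhu}

Now let $\g$ be a simple Lie algebra or $\osp_{1|2n}$, and $\kappa\neq0$. The Miura map embeds $\W^k(\g)$ in $\pi_\h$, tensored with a free fermion $\phi$ in the case of $\osp_{1|2n}$. It identifies $R_{\W^k(\g)}$ with $\C[\h]^W$ for a Lie algebra. For $\osp_{1|2n}$, the formulas for the generators in \cite[\S5]{G22} give
\begin{align}\label{eq:Rosp}
R_{\W^k(\osp_{1|2n})}\simeq\C[\h]^W\oplus\C[\h]^W\,h_1\cdots h_n\,\phi,\qquad\phi^2=0 .
\end{align}
The two summands correspond to the center and the anticenter in the ghost center. In all cases $X_{\W^k(\g)}=\h/W$.

\begin{theorem}\label{thm:Zhu}
For a quotient $V=\W^k(\g)/I$, the following are equivalent.
\begin{enumerate}
\item $V$ is lisse.
\item The untwisted Zhu algebra of $V$ is finite-dimensional.
\item $V$ has finitely many simple positive-energy modules.
\end{enumerate}
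\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are standard. Suppose that $V$ is not lisse. Then $X_V$ contains the image of some non-zero $\chi\in\h$. We may assume that the centralizer of $\chi$ is a standard Levi subalgebra $\fl=\fz\oplus\fl'$, with Weyl group $W_\fl$. Let $F=\pi_\fz\otimes F'$ be the principal $\W$-algebra of $\fl$ at the corresponding level. If $\g=\osp_{1|2n}$ and $\fl$ is purely even, we include the free fermion in $F'$.

For generic $k$, the Miura image is the joint kernel of the screening operators of the simple roots \cite{FF,G17}. So the Miura image of $\W^k(\g)$ lies in that of $F$. The Miura maps are injective at all levels (see \cite[\S3]{G22}), so in each degree these images vary continuously with $k$. Hence the inclusion $\iota\colon\W^k(\g)\to F$ exists for all $\kappa\neq0$. This is the parabolic induction of \cite{G20}.

For a Lie algebra, $\iota$ induces the map $\h/W_\fl\to\h/W$, which is \'etale at $\chi$. For $\osp_{1|2n}$, suppose that exactly the last $m$ coordinates of $\chi$ vanish. The odd generator of $R_F$ is $h_{n-m+1}\cdots h_n\phi$. By \eqref{eq:Rosp}, the odd generator of $R_{\W^k(\g)}$ is its product with $h_1\cdots h_{n-m}$, which is non-zero at $\chi$. In both cases $\tau_\chi\circ\iota$ satisfies \eqref{eq:onto}.

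By Lemma \ref{lem:dense}, $\iota(I)$ generates a proper ideal of $F$. So $\iota$ induces a homomorphism $V\to\pi_\fz\otimes B$ for a non-zero quotient $B$ of $F'$. Each $\pi_{\fz,\nu}\otimes B$ is then a positive-energy $V$-module with one-dimensional top space. Its lowest conformal weight is a polynomial in $\nu$ with leading term $(\nu|\nu)/2\kappa$. Since $\fz\neq0$, (3) fails.
\end{proof}
\end{theorem}

\end{document}
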